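\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathsf P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ob}{\mathfrak o}
\newcommand{\del}{\partial}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\cl}{\operatorname{cl}}
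\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cross}{\operatorname{cr}}
\newcommand{\cris}{\operatorname{cris}}

\begin{document}

\title[Minimal classes in positive characteristic]{On minimal classes of abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a very general principally polarized abelian variety $(A,\Theta)$ in characteristic $p>0$, every positive-dimensional subvariety of codimension $c$ has class $m\cdot[\Theta]^c/c!$, where $m$ is divisible by all positive integers up to $(c+1)/2$. This includes the powers of $p$. It follows that for every $p$, the cokernel of the crystalline cycle class map on ordinary abelian varieties contains $p$-power torsion of unbounded order. For one-cycles, our bound is sharp in dimensions at most six. The proof relies on the Cohen--Macaulay property of absolute integral closures.
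\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g$ over an algebraically closed field $k$, and fix a prime $\ell$ invertible in $k$. The minimal classes of $A$ are
\begin{align}\label{def:theta}
\theta_c:=[\Theta]^c/c!\in H^{2c}(A,\Q_\ell(c)).
\end{align}
They are integral in $\ell$-adic cohomology, and their analogues in Betti and crystalline cohomology are integral as well. We are interested in the multiples of $\theta_c$ that are algebraic, that is, classes of cycles with integer coefficients. For $c=g-1$, this is closely related to the question whether $A$ is a direct factor of a product of Jacobians; see \cite{BGF,voisin}.

Over $\C$, Engel, de Gaay Fortman and Schreieder \cite{EGFS} showed that for very general $A$ of dimension $g\geq4$, no odd multiple of $\theta_c$ with $2\leq c\leq g-1$ is algebraic. Engel and Schreieder \cite{ES} then proved that if $m\theta_c$ is algebraic and $c<g$, then $m$ is divisible by every prime up to $(c+1)/2$.

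These results do not pass to characteristic $p$ by specialization, because a variety may acquire new cycles under reduction. Moreover, $\ell$-adic methods do not see the $p$-primary part of $m$, and the fields of definition of the cycles may be wildly ramified along any degeneration that one tries to use. The main result of this paper gives a lower bound in positive characteristic which covers all prime powers, including those of $p$. For a positive integer $q$, we put
$$
d(q):=\lcm(1,2,\dots,q).
$$

\begin{theorem}\label{thm:main}
Let $k$ be an uncountable algebraically closed field of characteristic $p>0$ and let $(A,\Theta)$ be a very general principally polarized abelian variety of dimension $g$ over $k$. Then every subvariety $Z\subset A$ of codimension $1\leq c\leq g-1$ has class $m\theta_c$ for an integer $m$ that is divisible by $d(\lfloor (c+1)/2\rfloor)$.

In particular, the degree $\Theta\cdot C$ of every curve $C\subset A$ is divisible by $g\cdot d(\lfloor g/2\rfloor)$.
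\end{theorem}

Since cycles specialize, Theorem \ref{thm:main} implies the same divisibility in characteristic zero, and hence the theorem of \cite{ES}. The part of Theorem \ref{thm:main} that concerns the prime $p$ has the following cohomological meaning.

\begin{corollary}\label{cor:cris}
In the situation of Theorem \ref{thm:main}, let $e\geq 1$ and assume that $2p^e-1\leq c\leq g-1$. Then the cokernel of the crystalline cycle class map
$$
\CH^c(A)\otimes\Z_p\longrightarrow H^{2c}_{\cris}(A/W(k))^{\varphi=p^c}
$$
contains an element of order $p^e$.
\end{corollary}

In small dimensions, the lower bound meets the upper bounds that come from Prym and Prym--Tyurin varieties \cite{beauville,ADFIO}. This gives a complete answer for one-cycles, also in characteristics $2$ and $3$.

\begin{corollary}\label{cor:sharp}
Let $(A,\Theta)$ be as in Theorem \ref{thm:main}. For $g=4,5,6$, the smallest positive integer $m$ such that $m\theta_{g-1}$ is algebraic is $2,2,6$, respectively.
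\end{corollary}

The abelian varieties in Theorem \ref{thm:main} are ordinary. There is a version for the other Newton strata, in which the dimension is replaced by the $p$-rank.

\begin{theorem}\label{thm:newton}
Let $k$ be an uncountable algebraically closed field of characteristic $p>0$. Let $(A,\Theta)$ be a very general member of a Newton stratum of $p$-rank $f\geq 2$ in the moduli space of principally polarized abelian varieties of dimension $g$ over $k$. If $m\theta_{g-1}$ is algebraic, then $d(\lfloor f/2\rfloor)$ divides $m$.
\end{theorem}

Both theorems follow from a statement about one explicit abelian variety. Let $F$ be the fraction field of $\overline\F_p[[t_{ij}\mid 0\leq i<j\leq g]]$ and let $U$ be the group of functions $u:\{0,\dots,g\}\to\Z$ with $u(0)=0$. Mumford's construction \cite{mumford,FC} attaches to the period pairing
\begin{align}\label{def:periods}
U\times U\longrightarrow F^\ast,\qquad (u,u')\longmapsto\prod_{i<j}t_{ij}^{(u(i)-u(j))(u'(i)-u'(j))}
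\end{align}
a principally polarized abelian variety of dimension $g$ over $F$. We denote by $A_g^\circ$ its base change to an algebraic closure $\overline F$.

\begin{theorem}\label{thm:mumford}
Let $g\geq2$. If multiplication by $m$ on $A_g^\circ$ factors through a product of Jacobians of smooth projective curves over $\overline F$, then $d(\lfloor g/2\rfloor)$ divides $m$.
\end{theorem}

The idea of degenerating along the matroid of a graph, and of comparing the result with the dual graphs of degenerating curves, is due to \cite{EGFS,ES}. We use it as follows. The character groups of the degenerate fibres form a sheaf $L$ on the base, to which we attach an obstruction class. For a family of curves, the corresponding sheaf is the abelianization of a sheaf of free groups. This forces $m$ to kill the obstruction on some alteration of the base. We show that no alteration can lower the order of the obstruction. At the prime $p$, this rests on the theorem of Hochster and Huneke \cite{HH} that absolute integral closures are Cohen--Macaulay. Finally, a version of Pirashvili's vanishing lemma \cite{pirashvili} shows that $m$ has to clear the denominators of the first $\lfloor g/2\rfloor$ terms of $\log(1+x)$.

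We do not determine the smallest algebraic multiple of $\theta_{g-1}$ for $g\geq7$. Our method also needs parameters and says nothing about abelian varieties over $\overline\F_p$. Over that field, a theorem of Schoen \cite{schoen} shows that, under the Tate conjecture for divisors on surfaces, there is no obstruction for one-cycles at primes different from $p$.

\section{Preliminaries}\label{sec:prelim}

Let $\mathcal W$ be an irreducible locally closed subset of the moduli space of principally polarized abelian varieties of dimension $g$ over $\overline\F_p$. A member of $\mathcal W$ over an algebraically closed field is very general if its moduli point lies over the generic point of $\mathcal W$. Cycle classes are compatible with specialization, and the group of algebraic classes does not change under extensions of algebraically closed fields. Hence if $m\theta_c$ is algebraic on a very general member of $\mathcal W$, then it is algebraic on every member.

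A morphism from a smooth projective connected curve $C$ to $A$ induces a homomorphism $f:JC\to A$. We denote by $f^\dagger:A\to JC$ its adjoint with respect to the principal polarizations. The following lemma goes back to Matsusaka \cite{matsusaka}.

\begin{lemma}\label{lem:matsusaka}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g$ over an algebraically closed field and let $m\in\Q$. If $m\theta_{g-1}$ is algebraic, then $m$ is an integer and multiplication by $m$ on $A$ factors through a product of Jacobians.
\end{lemma}

\begin{proof}
Write $m\theta_{g-1}=\sum n_\alpha\cl(C_\alpha)$ and let $f_\alpha:J_\alpha\to A$ be the homomorphism attached to the normalization of $C_\alpha$. Let $\langle\ ,\ \rangle$ be the pairing on $H^1(A,\Q_\ell)$ induced by the polarization. For $x,y\in H^1(A,\Q_\ell)$ we have
$$
\int_A\theta_{g-1}\cup x\cup y=\langle x,y\rangle\quad\text{and}\quad\int_A\cl(C_\alpha)\cup x\cup y=\langle x,(f_\alpha f_\alpha^\dagger)^\ast y\rangle .
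$$
Thus the endomorphism $\sum n_\alpha f_\alpha f_\alpha^\dagger$ acts on $H^1(A,\Q_\ell)$ as the scalar $m$. It follows that $m\in\Z$ and that $\sum n_\alpha f_\alpha f_\alpha^\dagger=m\cdot\id_A$.
\end{proof}

Sheaves on schemes are \'etale sheaves. We call a scheme absolutely integrally closed if it is integral and normal, with algebraically closed function field. The next lemma is standard; cf.\ \cite[\S3]{bhatt}.

\begin{lemma}\label{lem:aic}
Let $B'\to B$ be a proper, surjective and generically finite morphism of integral noetherian schemes. Let $Y$ and $B^+$ be the normalizations of $B'$ and $B$ in an algebraic closure of the function field of $B'$, and let $f:Y\to B^+$ be the induced morphism. Then $\mathcal G\to Rf_\ast f^\ast\mathcal G$ is an isomorphism for every abelian sheaf $\mathcal G$ on $B^+$ with finite stalks.
\end{lemma}

\begin{proof}
Let $M$ be a finite abelian group. If $X$ is absolutely integrally closed with generic point $\eta:\Spec\kappa\to X$, then $R\eta_\ast M=M$ and so $R\Gamma(X,M)=M$. The local rings of $B^+$ are strictly henselian, and the base change of $Y$ to any of them is absolutely integrally closed. Hence $Rf_\ast M=M$.

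The morphism $f$ is the composition of the integral morphism $Y\to B'\times_BB^+$ with a proper one. Thus $Rf_\ast$ commutes with base change on torsion sheaves, and every geometric fibre $Y_b$ satisfies $R\Gamma(Y_b,M)=M$. We conclude by taking for $M$ the stalks of $\mathcal G$.
\end{proof}

A presheaf on a small category $\mathsf C$ is a contravariant functor to abelian groups, and $D(\mathsf C)$ is the derived category of presheaves. Complexes are indexed homologically, so that $M[j]$ is the object $M$ placed in degree $j$. We identify a simplicial abelian group with its normalized chain complex.

For an abelian group $M$, let $I(M)\subset\Z[M]$ be the augmentation ideal of the group ring. For $q\geq1$ we put
$$
P_q(M):=I(M)/I(M)^{q+1}.
$$
There are natural surjections $I(M)\to P_q(M)\stackrel{\epsilon}\to M$ with $\epsilon([x]-[0])=x$. The cross effects of $P_q$ give a natural decomposition
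\begin{align}\label{eq:cross}
P_q\Big(\bigoplus_{x\in X}M_x\Big)=\bigoplus_{\emptyset\neq X'\subset X}\cross_{|X'|}P_q\big((M_x)_{x\in X'}\big)
\end{align}
for every finite set $X$; see \cite[\S9]{EM}. The functor $\cross_aP_q$ vanishes as soon as one of its $a$ arguments is zero, and it vanishes identically for $a>q$.

\section{An obstruction class}\label{sec:obstruction}

Throughout the rest of this paper, we fix $g\geq2$ and put $q:=\lfloor g/2\rfloor$.

\subsection{Construction of the class \texorpdfstring{$\ob$}{o}}\label{subsec:construction}

Let $V=\{0,\dots,g\}$ and let $S$ be the set of edges of the complete graph on $V$. Let $\PP$ be the set of subsets of $S$, ordered by inclusion. Recall that $U$ is the group of functions $u:V\to\Z$ with $u(0)=0$. For $J\in\PP$, we define
$$
K(J):=\{u\in U\mid u(i)=u(j)\text{ for all }\{i,j\}\in J\}\quad\text{and}\quad L(J):=U/K(J).
$$
This gives an exact sequence $0\to K\to U\to L\to0$ of presheaves on $\PP$, where $U$ is constant. Let $\del:L[1]\to K[2]$ be its connecting morphism.

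Let $S^2=\Delta^2/\del\Delta^2$ be the simplicial sphere. The simplicial presheaf $E:=K\otimes\widetilde\Z[S^2]$ has normalized complex $K[2]$. We apply $P_q$ in each simplicial degree and get a complex $Q:=P_q(E)$ with a morphism $\epsilon:Q\to K[2]$. We define $\ob$ as the composition
\begin{align}\label{def:ob}
\ob:L[1]\stackrel{\del}\longrightarrow K[2]\longrightarrow\Cone(\epsilon)
\end{align}
in $D(\PP)$.

For a group $\Phi$, let $\widetilde C(\Phi)$ be the reduced chain complex of its nerve. It computes the reduced homology of $\Phi$ and comes with a natural Hurewicz morphism $h:\widetilde C(\Phi)\to\Phi^{\rm ab}[1]$. We use the same notation for presheaves and sheaves of groups.

\begin{lemma}\label{lem:hurewicz}
The composition $\ob\circ h:\widetilde C(L)\to\Cone(\epsilon)$ is zero in $D(\PP)$.
\end{lemma}

\begin{proof}
The nerve $NL$ of $L$ is the simplicial presheaf with normalized complex $L[1]$, and $h$ is the natural map $I(NL)\to NL$. Let $E'$ be the simplicial presheaf whose normalized complex is $K\to U$, placed in degrees $2$ and $1$. Up to sign, $\del$ is represented by the diagram $NL\leftarrow E'\to E$. The left arrow is a weak equivalence, and so $I(E')\to I(NL)$ is a quasi-isomorphism. The composition $I(E')\to E'\to E$ equals
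$$
I(E')\longrightarrow I(E)\longrightarrow P_q(E)\stackrel{\epsilon}\longrightarrow E .
$$
Hence $\del\circ h$ factors through $\epsilon$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:terms}
The complex $Q$ is concentrated in degrees $2\leq j\leq2q$, and $Q_2=P_q(K)$. For $j\geq3$, the presheaf $Q_j$ is a finite direct sum of presheaves $\cross_aP_q(K,\dots,K)$ with $a\geq2$.
\end{lemma}

\begin{proof}
Let $X_j$ be the set of $j$-simplices of $S^2$ other than the base point. An element of $X_j$ is a monotone surjection $\{0,\dots,j\}\to\{0,1,2\}$, and it is determined by its two jumps in $\{1,\dots,j\}$. The degeneracy maps $X_{j-1}\to X_j$ are injective, and their images are the sets of surjections that do not jump at a given place.

By (\ref{eq:cross}), $Q_j$ is therefore the sum of the terms $\cross_{|X'|}P_q(K,\dots,K)$ over those non-empty subsets $X'\subset X_j$ whose jumps cover $\{1,\dots,j\}$. Such a subset satisfies $2|X'|\geq j$, and its term vanishes if $|X'|>q$. Since $X_0=X_1=\emptyset$ and $|X_2|=1$, the lemma follows.
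\end{proof}

\subsection{A vanishing theorem on the partition lattice}

Let $\Pi$ be the set of partitions of $V$, where $\sigma\leq\pi$ means that $\sigma$ refines $\pi$. We embed $\Pi$ into $\PP$ by sending a partition to the set of edges that lie within its blocks. We regard $\pi\in\Pi$ as the set of its blocks, pointed by the block of $0$. This defines a functor $\iota:\Pi\to\Gamma$ to (a small model of) the category of finite pointed sets. If $\tau$ is the presheaf on $\Gamma$ that sends $T$ to the group of pointed maps $T\to\Z$, then $K|_\Pi=\iota^\ast\tau$.

For $\sigma\in\Pi$ and $a\geq0$, consider the covariant functor $Z_{\sigma,a}$ on $\Pi$ whose value at $\pi$ is the free abelian group $\Z[\pi^a]$ if $\sigma\leq\pi$, and zero otherwise. We put
$$
H(\sigma,a):=Z_{\sigma,a}\otimes^L_\Pi K ,
$$
computed by the bar complex. There is an evaluation map
$$
\ev_{\sigma,a}:H(\sigma,a)\longrightarrow K(\sigma)\oplus\Z^a,\qquad (b_1,\dots,b_a)\otimes u\longmapsto(u,u(b_1),\dots,u(b_a)).
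$$

\begin{lemma}\label{lem:connectivity}
The cone of $\ev_{\sigma,a}$ has no homology in degrees less than $|\sigma|-1$.
\end{lemma}

\begin{proof}
The functor $Z_{\sigma,0}$ is representable, so $\ev_{\sigma,0}$ is a quasi-isomorphism.

For a non-empty set $T$ of blocks of $\sigma$, let $\sigma_T$ be the partition obtained by merging them. Consider the complex
\begin{align}\label{eq:resolution}
\bigoplus_{\emptyset\neq T\subset\sigma}Z_{\sigma_T,a},
\end{align}
where the term of $T$ has degree $|T|-1$ and the differential is that of the simplex with vertex set $\sigma$. Its value at $\pi\geq\sigma$ is the tensor product of $\Z[\pi^a]$ with the chain complex of a disjoint union of simplices, one for each block of $\pi$. Hence (\ref{eq:resolution}) is a resolution of $Z_{\sigma,a+1}$.

We first treat $a=1$. There is nothing to prove if $|\sigma|=1$, so let $|\sigma|\geq2$. The above resolution identifies $H(\sigma,1)$ with the complex $\bigoplus_TK(\sigma_T)$. We have an exact sequence of complexes
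$$
0\longrightarrow\bigoplus_TK(\sigma_T)\longrightarrow\bigoplus_T\big(K(\sigma)\oplus\Z\big)\longrightarrow\bigoplus_T\Z^T\longrightarrow0,
$$
where the first map sends $u$ to $u$ together with its value on $T$, and the second sends $(u,n)$ to $(u(b)-n)_{b\in T}$. The complex in the middle is a resolution of $K(\sigma)\oplus\Z$. The complex on the right is the sum, over $b\in\sigma$, of the chain complexes of the simplex relative to the facet opposite to $b$. It is therefore acyclic, and so $\ev_{\sigma,1}$ is a quasi-isomorphism.

We now pass from $a$ to $a+1$. By (\ref{eq:resolution}), the map $\ev_{\sigma,a+1}$ is the composition
$$
\operatorname{Tot}\bigoplus_TH(\sigma_T,a)\longrightarrow\bigoplus_T\big(K(\sigma_T)\oplus\Z^a\big)\longrightarrow K(\sigma)\oplus\Z^{a+1}.
$$
For $|\sigma|\geq2$, the second map is a quasi-isomorphism by the previous paragraph. The cone of the first is filtered by the cones of the maps $\ev_{\sigma_T,a}$, shifted by $|T|-1$. By induction, these have no homology in degrees less than
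$$
(|\sigma_T|-1)+(|T|-1)=|\sigma|-1 .
$$
This completes the induction.
\end{proof}

The following proposition says that Pirashvili's lemma \cite{pirashvili} holds on $\Pi$ in a range of degrees. The first part of the proof is his argument.

\begin{proposition}\label{prop:vanishing}
Let $\Psi$ be a functor from pairs of finitely generated free abelian groups to abelian groups, such that $\Psi(M,0)=\Psi(0,M)=0$ for all $M$. Then
$$
\Ext^i_\Pi(K,\Psi(K,K))=0\qquad\text{for all }i\leq g-2 .
$$
\end{proposition}

\begin{proof}
Let $G$ be the presheaf on $\Gamma\times\Gamma$ given by $G(T,T')=\Psi(\tau(T),\tau(T'))$, and let $\delta:\Gamma\to\Gamma\times\Gamma$ be the diagonal. Then $\Psi(K,K)=\iota^\ast\delta^\ast G$.

If a functor $f$ is left adjoint to $f'$, then the exact functor $f^\ast$ on presheaves is left adjoint to the exact functor $f'^\ast$, and this adjunction extends to $\Ext$ groups. The wedge sum is left adjoint to $\delta$, and $\tau(T\vee T')=\tau(T)\oplus\tau(T')$. Hence
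$$
\Ext^i_\Gamma(\tau,\delta^\ast G)=\Ext^i_{\Gamma\times\Gamma}(\pr_1^\ast\tau,G)\oplus\Ext^i_{\Gamma\times\Gamma}(\pr_2^\ast\tau,G).
$$
The projection $\pr_1$ is left adjoint to $T\mapsto(T,\ast)$, and $G(T,\ast)=0$. Thus the first summand vanishes, and so does the second by symmetry. The constant presheaf $\Z$ on $\Gamma$ is represented by $\ast$, where $\delta^\ast G$ vanishes. Altogether,
\begin{align}\label{eq:pirashvili}
\Ext^i_\Gamma(U\oplus\tau,\delta^\ast G)=0\qquad\text{for all }i .
\end{align}

Let $L\iota_!$ be the derived left adjoint of $\iota^\ast$. Let $\hat0\in\Pi$ be the partition into $g+1$ singletons. If $T$ has $a$ elements other than the base point, then $\Hom_\Gamma(T,\pi)=\pi^a$ and so $(L\iota_!K)(T)=H(\hat0,a)$. The inclusion $K\subset U$ and the identity of $K$ induce by adjunction a morphism $L\iota_!K\to U\oplus\tau$, whose value at $T$ is $\ev_{\hat0,a}$. By Lemma \ref{lem:connectivity}, its cone $C$ has no homology in degrees less than $g$. In the exact sequence
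$$
\Ext^i_\Gamma(U\oplus\tau,\delta^\ast G)\longrightarrow\Ext^i_\Pi(K,\iota^\ast\delta^\ast G)\longrightarrow\Hom_{D(\Gamma)}(C,\delta^\ast G[i+1]),
$$
the last group therefore vanishes for $i+1<g$. The first group vanishes by (\ref{eq:pirashvili}), and the proposition follows.
\end{proof}

\subsection{The order of \texorpdfstring{$\ob$}{o}}

\begin{proposition}\label{prop:order}
If $m\cdot\ob=0$ in $D(\PP)$, then $d(q)$ divides $m$.
\end{proposition}

\begin{proof}
We restrict all presheaves to $\Pi$. Since $m\cdot\ob=0$, the $m$-th multiple of the morphism $K[2]\to\Cone(\epsilon)$ factors through $K[2]\to U[2]$. The constant presheaf $\Z$ is represented by the partition with one block. There $K$ vanishes, and hence so does $\Cone(\epsilon)$. Thus every morphism $U[2]\to\Cone(\epsilon)$ in $D(\Pi)$ is zero. It follows that there is a morphism $\psi:K[2]\to Q$ with $\epsilon\circ\psi=m$.

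By Lemma \ref{lem:terms} and Proposition \ref{prop:vanishing}, we have
$$
\Hom_{D(\Pi)}(K[2],Q_j[j])=\Ext^{j-2}_\Pi(K,Q_j)=0\qquad\text{for }3\leq j\leq2q,
$$
because $2q-2\leq g-2$. Hence $\psi$ factors through the subcomplex $Q_2[2]\subset Q$. We obtain a morphism of presheaves $\phi:K\to P_q(K)$ with $\epsilon\circ\phi=m$. By Proposition \ref{prop:vanishing} for $i=0$, the composition
\begin{align}\label{eq:primitive}
K\stackrel{\phi}\longrightarrow P_q(K)\longrightarrow P_q(K\oplus K)\longrightarrow\cross_2P_q(K,K)
\end{align}
is zero, where the second arrow is induced by the diagonal.

We evaluate this at a partition with two blocks, where $K\cong\Z$. We have $P_q(\Z)=(x)/(x)^{q+1}$ with $x=[1]-[0]$, and $P_q(\Z^2)=(x,y)/(x,y)^{q+1}$. The diagonal sends $x$ to $x+y+xy$. Write $\phi(1)=f(x)=\sum_{i=1}^qf_ix^i$ with $f_i\in\Z$. Then $f_1=m$, and the vanishing of (\ref{eq:primitive}) means that
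$$
f(x+y+xy)\equiv f(x)+f(y)\mod(x,y)^{q+1}.
$$
Differentiating with respect to $y$ at $y=0$ gives $(1+x)f'(x)\equiv m$ modulo $x^q$. Hence $if_i=(-1)^{i-1}m$ for $1\leq i\leq q$, and so each of the integers $1,\dots,q$ divides $m$.
\end{proof}

\section{Passing to the absolute integral closure}\label{sec:descent}

Let $R=\overline\F_p[[t_s\mid s\in S]]$, with fraction field $F$, and let $B=\Spec R$. We put $r:=|S|=\dim B$ and $t:=\prod_st_s$. Let $R^+$ be the integral closure of $R$ in $\overline F$ and let $B^+=\Spec R^+$. This is a local scheme, because $R$ is henselian.

A presheaf on $\PP$ is the same as a sheaf for the topology on $\PP$ whose open sets are the subsets that are closed under passing to smaller elements. The map
$$
B\longrightarrow\PP,\qquad b\longmapsto J(b):=\{s\in S\mid t_s(b)=0\}
$$
is continuous. For every $B$-scheme $X$, we thus get an exact functor $\lambda_X^\ast$ from presheaves on $\PP$ to sheaves on $X$. It commutes with tensor products. The aim of this section is the following.

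\begin{theorem}\label{thm:faithful}
Let $B'\to B$ be a proper, surjective and generically finite morphism from an integral scheme whose function field is embedded in $\overline F$. Let $Y$ be the normalization of $B'$ in $\overline F$. Let $M$ and $M'$ be bounded complexes of presheaves of finitely generated abelian groups on $\PP$. Then
$$
\lambda_Y^\ast:\Hom_{D(\PP)}(M,M')\longrightarrow\Hom_{D(Y)}(\lambda_Y^\ast M,\lambda_Y^\ast M')
$$
is injective.
\end{theorem}

\subsection{Duality on \texorpdfstring{$\PP$}{P}}

Let $n$ be a prime power and let $\Lambda=\Z/n$. In this subsection we work in the derived category of presheaves of $\Lambda$-modules on $\PP$, and tensor products are derived.

For $J\in\PP$, let $\Lambda_J$ be the presheaf whose value at $J'$ is $\Lambda$ if $J'\subset J$, and zero otherwise. Then $\RHom(\Lambda_J,M)=M(J)$ and $\Lambda_J\otimes\Lambda_{J'}=\Lambda_{J\cap J'}$. We call a complex perfect if it lies in the thick subcategory generated by the $\Lambda_J$. Let $\Lambda^{\rm cl}$ be the presheaf with value $\Lambda$ at $S$ and zero elsewhere. The Koszul resolution
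\begin{align}\label{eq:koszul}
0\longrightarrow\Lambda_\emptyset\longrightarrow\bigoplus_{|J|=1}\Lambda_J\longrightarrow\dots\longrightarrow\bigoplus_{|J|=r-1}\Lambda_J\longrightarrow\Lambda_S\longrightarrow\Lambda^{\rm cl}\longrightarrow0
\end{align}
defines a morphism $\omega:\Lambda^{\rm cl}[-r]\to\Lambda_\emptyset$. It also shows that $\RHom(\Lambda^{\rm cl}[-r],\Lambda_J)$ is zero for $J\neq\emptyset$, and that it is the free module $\Lambda\cdot\omega$ in degree zero for $J=\emptyset$.

\begin{lemma}\label{lem:duality}
Let $\phi:M\to M'$ be a nonzero morphism of perfect complexes. Then there is a perfect complex $N$ and morphisms $\alpha$ and $\beta$ such that the composition
$$
\Lambda^{\rm cl}[-r]\stackrel{\alpha}\longrightarrow M\otimes N\stackrel{\phi\otimes\id}\longrightarrow M'\otimes N\stackrel{\beta}\longrightarrow\Lambda_\emptyset
$$
is a nonzero multiple of $\omega$.
\end{lemma}

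\begin{proof}
For any complex $C$, composition defines a map
\begin{align}\label{eq:pairing}
\Hom(C,\Lambda_\emptyset)\longrightarrow\Hom_\Lambda\big(\Hom(\Lambda^{\rm cl}[-r],C),\Lambda\cdot\omega\big).
\end{align}
Both sides are cohomological functors of $C$, because $\Lambda$ is self-injective. By the above computation, (\ref{eq:pairing}) is an isomorphism for all shifts of all $\Lambda_J$. Hence it is an isomorphism for all perfect $C$.

Let $\mathbb D$ be the derived internal Hom functor with target $\Lambda_\emptyset$. Then $(\mathbb D\Lambda_J)(J')=\Lambda_\emptyset(J\cap J')$, so that $\mathbb D\Lambda_J=\Lambda_{S\setminus J}$. The biduality map $\Lambda_J\to\mathbb D\mathbb D\Lambda_J=\Lambda_J$ is an isomorphism at $\emptyset$, and hence everywhere. It follows that $N:=\mathbb DM'$ is perfect and that $M'\cong\mathbb DN$.

Let $\beta:M'\otimes N\to\Lambda_\emptyset$ be the evaluation map. Under the isomorphism $\Hom(M,M')\cong\Hom(M\otimes N,\Lambda_\emptyset)$, the morphism $\phi$ corresponds to $\beta\circ(\phi\otimes\id)$, which is thus nonzero. The existence of $\alpha$ follows from (\ref{eq:pairing}) for $C=M\otimes N$.
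\end{proof}

\subsection{The class \texorpdfstring{$\omega$}{omega} survives}

\begin{proposition}\label{prop:omega}
The morphism $\lambda_{B^+}^\ast\omega$ has order $n$.
\end{proposition}

\begin{proof}
Let $X$ be $B^+$ or the normalization of $B$ in a finite extension of $F$. Let $j:X^\circ\to X$ be the open subset where $t\neq0$, and let $H^\ast_\mm$ denote cohomology with support in the closed point. The pullback of $\Lambda_\emptyset$ to $X$ is $j_!\Lambda$, and the pullback of $\Lambda^{\rm cl}$ is the skyscraper sheaf at the closed point. Composition with $\lambda_X^\ast\omega$ therefore defines maps
$$
c:H^i(X^\circ,\mathcal G)\longrightarrow H^{i+r}_\mm(X,\mathcal G),
$$
natural in the complex of sheaves $\mathcal G$. By (\ref{eq:koszul}), these are up to sign the edge maps of the \v Cech spectral sequence for the covering of the punctured spectrum by the open sets $\{t_s\neq0\}$. The class in question is $c(1)\in H^r_\mm(B^+,j_!\Lambda)$.

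\smallskip
\emph{Case 1: $n=p^e$.}
The theorem of Hochster and Huneke \cite{HH} says that every system of parameters of an excellent local domain of characteristic $p$ is a regular sequence on its absolute integral closure. We apply this to the $t_s$. We find that $H^i_\mm(R^+)=0$ for $i<r$, and that the \v Cech class of $1/t$ in $H^r_\mm(R^+)$ is nonzero.

The Artin--Schreier sequences on $B^+$ and on the closed subscheme $\{t=0\}$ give an exact sequence
$$
0\longrightarrow j_!\Z/p\longrightarrow t\mathcal O_{B^+}\xrightarrow{\ x\mapsto x^p-x\ }t\mathcal O_{B^+}\longrightarrow0 .
$$
Since $t\mathcal O_{B^+}\cong\mathcal O_{B^+}$, we get $H^i_\mm(B^+,j_!\Z/p)=0$ for $i<r$. By induction, the same holds with $\Z/p^{e-1}$ in place of $\Z/p$. Hence the map
\begin{align}\label{eq:injective}
H^r_\mm(B^+,j_!\Z/p)\longrightarrow H^r_\mm(B^+,j_!\Z/p^e),
\end{align}
induced by multiplication by $p^{e-1}$, is injective.

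The image of $c(1)\in H^r_\mm(B^+,j_!\Z/p)$ in $H^r_\mm(tR^+)$ is, up to sign, the \v Cech class of $1\in R^+[1/t]$. Under $tR^+\cong R^+$, it corresponds to the class of $1/t$, and so it is nonzero. By (\ref{eq:injective}), we get $p^{e-1}c(1)\neq0$ in $H^r_\mm(B^+,j_!\Z/p^e)$, as desired.

\smallskip
\emph{Case 2: $n$ is prime to $p$.}
Cohomology commutes with the limit that defines $B^+$. It therefore suffices to show that $c(1)\in H^r_\mm(X,j_!\Lambda)$ has order $n$ when $\nu:X\to B$ is the normalization in a finite normal extension of $F$. The automorphism group $G$ of this extension acts transitively on the geometric fibres of $\nu$, so that $(\nu_\ast\Lambda)^G=\Lambda$. Summation over $G$ thus defines a trace map $\tr:\nu_\ast\Lambda\to\Lambda$. It is surjective at the generic point, and so its cokernel is supported on a closed subset of $B$ of dimension at most $r-1$.

By Gabber's affine Lefschetz theorem \cite[Expos\'e XV]{ILO}, an affine open subset of an excellent strictly local scheme of dimension $d$ has cohomological dimension at most $d$ for $n$-torsion sheaves. Hence
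$$
H^{r+1}(B^\circ,\ker\tr)=0\quad\text{and}\quad H^r(B^\circ,\operatorname{coker}\tr)=0 .
$$
It follows that $\tr:H^r(X^\circ,\Lambda)\to H^r(B^\circ,\Lambda)$ is surjective.

We identify $\mu_n$ with $\Lambda$. Let $\gamma_0\in H^r(B^\circ,\Lambda)$ be the cup product of the Kummer classes of the $t_s$, and choose $\gamma\in H^r(X^\circ,\Lambda)$ with $\tr\gamma=\gamma_0$. Up to sign, $c(\gamma_0)$ is the product of the cycle classes of the divisors $\{t_s=0\}$. By purity \cite[Expos\'e XVI]{ILO}, it generates $H^{2r}_\mm(B,\Lambda)\cong\Lambda$.

Assume that $a\cdot c(1)=0$ in $H^r_\mm(X,j_!\Lambda)$ for some $a\in\Lambda$. We regard $\gamma$ as a morphism $j_!\Lambda\to j_!\Lambda[r]$ and deduce from the naturality of $c$ that $a\cdot c(\gamma)=0$. Applying $\nu_\ast j_!\Lambda\to\nu_\ast\Lambda\stackrel{\tr}\to\Lambda$, we obtain $a\cdot c(\gamma_0)=0$. Hence $a=0$, which finishes the proof.
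\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faithful}]
Let $\phi:M\to M'$ be nonzero. Since $\PP$ is a finite poset, $M$ and $M'$ have bounded resolutions by finite sums of representable presheaves. In particular, the group $\Hom(M,M')$ is finitely generated, and so $\phi$ is not divisible by some prime power $n$. Put $\Lambda=\Z/n$. As $\Hom(M,M')/n$ injects into $\Hom(M,M'\otimes^L\Lambda)$, the morphism $\phi\otimes^L\Lambda$ is a nonzero morphism of perfect complexes.

If $\lambda_Y^\ast\phi=0$, then Lemma \ref{lem:duality} gives a nonzero $a\in\Lambda$ with $a\cdot\lambda_Y^\ast\omega=0$. By Lemma \ref{lem:aic}, applied to $\mathcal G=j_!\Lambda$, this implies $a\cdot\lambda_{B^+}^\ast\omega=0$. This contradicts Proposition \ref{prop:omega}.
\end{proof}

\section{A construction of Mumford}\label{sec:mumford}

We use the following facts about a semi-abelian scheme $G$ over a normal noetherian integral scheme $X$.
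\begin{enumerate}[label=(\roman*)]
\item\label{item:extend} If $G'$ is another semi-abelian scheme over $X$, then every homomorphism between the generic fibres extends uniquely to a homomorphism $G\to G'$; see \cite[I.2.7]{FC}.
\item\label{item:characters} The character groups of the maximal tori in the geometric fibres of $G$ are the stalks of a constructible sheaf $\underline X(G)$. This sheaf is contravariant in $G$ and compatible with base change, and its generization maps are surjective; see \cite[I.2.10]{FC}.
\end{enumerate}

The pairing (\ref{def:periods}) is symmetric, and its value at $(u,u)$ lies in the maximal ideal of $R$ for all $u\neq0$. Mumford's construction therefore yields a semi-abelian scheme $\mathcal A$ over $B$; see \cite{mumford} and \cite[Chapter III]{FC}. Its generic fibre is a principally polarized abelian variety, whose base change to $\overline F$ is $A_g^\circ$. Its closed fibre is the torus with character group $U$. The $p$-torsion subgroup $\mu_p^g$ of this torus lifts to a subgroup scheme of $\mathcal A$, and so $A_g^\circ$ is ordinary.

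By \ref{item:characters}, the sheaf $\underline X(\mathcal A)$ is a quotient of the constant sheaf $U$. At a point $b\in B$, the kernel consists of those $u\in U$ for which the value of (\ref{def:periods}) at $(u,u)$ is a unit at $b$; see \cite[III.10.1]{FC} and \cite[\S4]{mumford}. This subgroup is $K(J(b))$. Hence
\begin{align}\label{eq:characters}
\underline X(\mathcal A)=\lambda_B^\ast L .
\end{align}

For Jacobians, the sheaf of characters has a special property.

\begin{lemma}\label{lem:curves}
Let $\mathcal C\to X$ be a stable curve with at least one marked point and let $\mathcal H=\underline X(\Pic^0_{\mathcal C/X})$. Then the Hurewicz morphism $h:\widetilde C(\mathcal H)\to\mathcal H[1]$ has a section in $D(X)$.
\end{lemma}

\begin{proof}
For a geometric point $x$ of $X$, let $G_x$ be the dual graph of $\mathcal C_x$, based at the component that contains the first marked point. Over a suitable \'etale neighbourhood of $x$, each node $e$ of $\mathcal C_x$ has a local equation $zw=a_e$. For $x'$ in this neighbourhood, the graph $G_{x'}$ is obtained from $G_x$ by contracting the edges $e$ with $a_e(x')\neq0$. These contractions are compatible with each other, and they make the fundamental groups $\pi_1(G_x)$ the stalks of a sheaf of groups $\Phi$.

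The character group of the maximal torus of $\Pic^0(\mathcal C_x)$ is $H_1(G_x,\Z)$, and the generization maps are induced by the contractions; see \cite[\S9.2]{BLR} and \cite[Expos\'e IX, \S12]{SGA7}. Thus $\Phi^{\rm ab}=\mathcal H$. The stalks of $\Phi$ are free groups, which have no homology in degrees at least two. Hence the composition
$$
\widetilde C(\Phi)\longrightarrow\widetilde C(\mathcal H)\stackrel{h}\longrightarrow\mathcal H[1]
$$
is a quasi-isomorphism, and the lemma follows.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:mumford}]
Let $C_1,\dots,C_a$ be smooth projective connected curves over $\overline F$, together with homomorphisms
$$
A_g^\circ\longrightarrow\prod_\alpha JC_\alpha\longrightarrow A_g^\circ
$$
whose composition is multiplication by $m$. We mark three points on each curve. The moduli stacks of stable pointed curves are proper. Hence there is a proper, surjective and generically finite morphism $B'\to B$ from an integral scheme, with function field in $\overline F$, over which each $C_\alpha$ extends to a stable pointed curve $\mathcal C_\alpha$; cf.\ \cite[2.24]{dJ}.

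After replacing $B'$ by its normalization in a finite extension, we may assume that $B'$ is normal and that the two homomorphisms are defined over its function field. By \ref{item:extend}, they extend to homomorphisms between $\mathcal A_{B'}$ and $\prod_\alpha\Pic^0_{\mathcal C_\alpha/B'}$. Put $\mathcal H_\alpha:=\underline X(\Pic^0_{\mathcal C_\alpha/B'})$ and $\mathcal L:=\lambda_{B'}^\ast L$. By \ref{item:characters} and (\ref{eq:characters}), we obtain morphisms
$$
u_\alpha:\mathcal L\longrightarrow\mathcal H_\alpha\quad\text{and}\quad v_\alpha:\mathcal H_\alpha\longrightarrow\mathcal L\quad\text{with}\quad\sum_\alpha v_\alpha u_\alpha=m .
$$

Let $s_\alpha:\mathcal H_\alpha[1]\to\widetilde C(\mathcal H_\alpha)$ be a section as in Lemma \ref{lem:curves}, and put
$$
s:=\sum_\alpha\widetilde C(v_\alpha)\circ s_\alpha\circ u_\alpha[1]:\ \mathcal L[1]\longrightarrow\widetilde C(\mathcal L).
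$$
Since $h$ is natural, we have $h\circ s=m$. Moreover, $\widetilde C(\mathcal L)=\lambda_{B'}^\ast\widetilde C(L)$. Lemma \ref{lem:hurewicz} thus yields
$$
m\cdot\lambda_{B'}^\ast\ob=\lambda_{B'}^\ast(\ob\circ h)\circ s=0 .
$$
By Lemma \ref{lem:terms}, the source and the target of $\ob$ are bounded complexes with finitely generated values. Hence Theorem \ref{thm:faithful} applies and shows that $m\cdot\ob=0$ in $D(\PP)$. By Proposition \ref{prop:order}, $d(\lfloor g/2\rfloor)$ divides $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The moduli spaces of principally polarized abelian varieties with symplectic level structure prime to $p$ are irreducible over $\overline\F_p$; see \cite[Chapter IV]{FC}. Hence the geometric monodromy group of the universal family on $H^1(A,\Z_\ell)$ is $\operatorname{Sp}_{2g}(\Z_\ell)$. Since $A$ is very general, $\cl(Z)$ is fixed by an open subgroup of this group. The invariants of such a subgroup in $\bigwedge^{2c}H^1(A,\Q_\ell)$ are spanned by $\theta_c$. Thus $\cl(Z)=m\theta_c$, and $m$ is rational because
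\begin{align}\label{eq:degree}
\Theta^{g-c}\cdot Z=m\cdot g!/c! .
\end{align}

Let $A'$ be any principally polarized abelian variety of dimension $g-c-1$ over $\overline F$. By specialization, $m\theta_c$ is algebraic on $A^\circ_{c+1}\times A'$. Restricting to $A^\circ_{c+1}\times\{0\}$, we find that $m\theta_c$ is the class of a one-cycle on $A^\circ_{c+1}$. By Lemma \ref{lem:matsusaka} and Theorem \ref{thm:mumford}, $m$ is an integer that is divisible by $d(\lfloor(c+1)/2\rfloor)$. The assertion about curves is the case $c=g-1$ of (\ref{eq:degree}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cris}]
The ring $H^\ast_{\cris}(A/W(k))$ is the exterior algebra on a free $W(k)$-module. Hence it contains the divided power $\theta:=[\Theta]^c/c!$, and $\varphi(\theta)=p^c\theta$. Since $c!\,\theta$ is algebraic, the image of $\theta$ in the cokernel has finite order, say $p^a$. Write $p^a\theta=\sum n_i\cl(Z_i)$ with $n_i\in\Z_p$ and subvarieties $Z_i$. By Theorem \ref{thm:main} and (\ref{eq:degree}), we have $\Theta^{g-c}\cdot Z_i=m_i\cdot g!/c!$ with $p^e\mid m_i$. Intersecting with $\Theta^{g-c}$ gives $p^a=\sum n_im_i$. Hence $a\geq e$, and $p^{a-e}\theta$ has order $p^e$ in the cokernel.
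\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The lower bounds are $d(2)=2$ and $d(3)=6$, by Theorem \ref{thm:main}. Over $\C$, a general principally polarized abelian variety of dimension $4$ or $5$ is a Prym variety \cite{beauville}, and a general one of dimension $6$ is a Prym--Tyurin variety of exponent $6$ \cite{ADFIO}. They thus contain curves of class $2\theta_{g-1}$ and $6\theta_{g-1}$, respectively. The moduli stack is smooth over $\Z$, and so these classes remain algebraic in characteristic $p$ by specialization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:newton}]
The Newton stratum in question is not supersingular, and so it is irreducible by a theorem of Chai and Oort \cite{CO}. Removing the slopes $0$ and $1$ from its Newton polygon leaves a symmetric Newton polygon in dimension $g-f$. Every symmetric Newton polygon is that of a principally polarized abelian variety over $\overline\F_p$ \cite{oort}; let $A'$ be one with the remaining slopes.

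Since $A_f^\circ$ is ordinary, the product $A_f^\circ\times A'_{\overline F}$ is a member of the given stratum. By specialization, $m\theta_{g-1}$ is algebraic on it. By Lemma \ref{lem:matsusaka}, multiplication by $m$ on this product factors through a product of Jacobians, and hence the same holds for its direct factor $A_f^\circ$. We conclude by Theorem \ref{thm:mumford}.
\end{proof}

\begin{thebibliography}{ADFIO20}

\bibitem[ADFIO20]{ADFIO}
V.\ Alexeev, R.\ Donagi, G.\ Farkas, E.\ Izadi and A.\ Ortega, \emph{The uniformization of the moduli space of principally polarized abelian 6-folds}, J.\ Reine Angew.\ Math.\ \textbf{761} (2020), 163--217.

\bibitem[Bea77]{beauville}
A.\ Beauville, \emph{Prym varieties and the Schottky problem}, Invent.\ Math.\ \textbf{41} (1977), 149--196.

\bibitem[BGF23]{BGF}
T.\ Beckmann and O.\ de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos.\ Math.\ \textbf{159} (2023), 1188--1213.

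\bibitem[Bha20]{bhatt}
B.\ Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BLR90]{BLR}
S.\ Bosch, W.\ L\"utkebohmert and M.\ Raynaud, \emph{N\'eron models}, Ergeb.\ Math.\ Grenzgeb.\ (3) \textbf{21}, Springer, 1990.

\bibitem[CO11]{CO}
C.-L.\ Chai and F.\ Oort, \emph{Monodromy and irreducibility of leaves}, Ann.\ of Math.\ \textbf{173} (2011), 1359--1396.

\bibitem[dJ96]{dJ}
A.\,J.\ de Jong, \emph{Smoothness, semi-stability and alterations}, Publ.\ Math.\ IH\'ES \textbf{83} (1996), 51--93.

\bibitem[EM54]{EM}
S.\ Eilenberg and S.\ Mac Lane, \emph{On the groups $H(\Pi,n)$, II}, Ann.\ of Math.\ \textbf{60} (1954), 49--139.

\bibitem[EGFS25]{EGFS}
P.\ Engel, O.\ de Gaay Fortman and S.\ Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[ES26]{ES}
P.\ Engel and S.\ Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

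\bibitem[FC90]{FC}
G.\ Faltings and C.-L.\ Chai, \emph{Degeneration of abelian varieties}, Ergeb.\ Math.\ Grenzgeb.\ (3) \textbf{22}, Springer, 1990.

\bibitem[HH92]{HH}
M.\ Hochster and C.\ Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann.\ of Math.\ \textbf{135} (1992), 53--89.

\bibitem[ILO14]{ILO}
L.\ Illusie, Y.\ Laszlo and F.\ Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem[Mat59]{matsusaka}
T.\ Matsusaka, \emph{On a characterization of a Jacobian variety}, Mem.\ Coll.\ Sci.\ Univ.\ Kyoto Ser.\ A \textbf{32} (1959), 1--19.

\bibitem[Mum72]{mumford}
D.\ Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compos.\ Math.\ \textbf{24} (1972), 239--272.

\bibitem[Oor00]{oort}
F.\ Oort, \emph{Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann.\ of Math.\ \textbf{152} (2000), 183--206.

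\bibitem[Pir88]{pirashvili}
T.\ Pirashvili, \emph{Higher additivizations}, Trudy Tbiliss.\ Mat.\ Inst.\ Razmadze \textbf{91} (1988), 44--54.

\bibitem[Sch98]{schoen}
C.\ Schoen, \emph{An integral analog of the Tate conjecture for one dimensional cycles on varieties over finite fields}, Math.\ Ann.\ \textbf{311} (1998), 493--500.

\bibitem[SGA7]{SGA7}
A.\ Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math.\ \textbf{288}, Springer, 1972.

\bibitem[Voi24]{voisin}
C.\ Voisin, \emph{Cycle classes on abelian varieties and the geometry of the Abel--Jacobi map}, Pure Appl.\ Math.\ Q.\ \textbf{20} (2024).

\end{thebibliography}

\end{document}
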